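\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{step}{Step}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HC}{HC}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}

\title{Blocks have nonzero Hochschild cohomology in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

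\begin{document}
\maketitle

\begin{abstract}
We show that a block of a finite group algebra with nontrivial defect groups has nonzero Hochschild cohomology in every degree. The same follows for twisted group algebras. Using cyclic homology, we show that an integer defined by class sums is a lower bound for the dimension of the Hochschild cohomology in all positive degrees at once. We then use the classification of finite simple groups to show that this integer is positive.
\end{abstract}

\section{Introduction}

Fix a prime $p$ and a $p$-modular system $(K,\cO,k)$, where $k$ is algebraically closed and $K$ is large enough for the groups which occur. The cohomology of a finite group of order divisible by $p$ can vanish in infinitely many degrees. For example $H^n(SL_2(5),k)=0$ when $p=2$ and $n\equiv 1,2 \pmod 4$. We ask whether the Hochschild cohomology of a block of positive defect can have any such gap.

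Earlier work has concentrated on degree one, where Linckelmann conjectured that it cannot (see~\cite[Question 7.4]{li18} and~\cite{abr}). Fleischmann, Janiszczak and Lempken~\cite{fjl} proved that $\HH^1(kG)\neq 0$ when $p$ divides $|G|$. Antrobus, Briggs and Rubio y Degrassi~\cite{abr} treated, among others, blocks of maximal defect for $p>5$. Antrobus~\cite{an26} treated abelian defect groups and gave a reduction in terms of fusion systems, and blocks of simple groups are studied in~\cite{arw}. Nonvanishing in degree one implies it in degree two, but we know of no formal way to reach the other degrees. Indeed Erdmann, Kl\'asz and Marczinzik~\cite{ekm} pose it as a question whether an indecomposable module for a group algebra with self-extensions in degree one has them in all degrees. We know of no earlier result covering all degrees, even for $kG$.

Our main result is the following.

\begin{theorem}\label{main}
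Let $G$ be a finite group and $kGb$ a block of $kG$ with nontrivial defect groups. Then $\HH^n(kGb)\neq 0$ for every $n\geq 0$.
\end{theorem}

Adapting a term from~\cite{fjl}, we call $g\in G$ \emph{non-Schur} if its $p$-part lies outside the derived subgroup $C_G(g)'$. Write $\hat g$ for the class sum of $g$ in $kG$. For a block $B=\cO Gb$ put
$$\rho(B)=\dim_k \langle\, b\hat g : g\in G \text{ is non-Schur}\,\rangle_k .$$
Theorem~\ref{main} follows from the two parts of the next result.

\begin{theorem}\label{rho}
Let $B=\cO Gb$ be a block of a finite group.
\begin{enumerate}[(a)]
\item $\dim_k\HH^n(kGb)\geq\rho(B)$ for every $n\geq 1$.
\item If $B$ has nontrivial defect groups, then $\rho(B)>0$.
\end{enumerate}
\end{theorem}

The relevance of the products $b\hat g$ in degree one was found in~\cite{abr}, using the description of the Batalin--Vilkovisky operator in~\cite{bkl}. Our passage to higher degrees rests on a divisibility property of the periodicity operator in cyclic homology.

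For (b) we follow the strategy of Eaton's work~\cite{ea24} on Suzuki $2$-groups. He isolates a condition on the defect group and its fusion which almost no block of a quasisimple group satisfies. He then passes to a reduced block and examines how the defect group meets the generalized Fitting subgroup. His condition is control of fusion. Ours is that every subsection lies in the derived subgroup of its own defect group. A comparable analysis, for blocks with transitive fusion, is made in~\cite{hkks}.

The paper is arranged as follows. In Section~\ref{cyclic} we prove Theorem~\ref{rho}(a) and show that $\rho$ is a Morita invariant. Section~\ref{schur} introduces the condition on subsections, and Section~\ref{quasi} determines when it can hold in a quasisimple group. Section~\ref{proofs} contains the reductions which prove Theorem~\ref{rho}(b), and Section~\ref{last} gives some consequences. Standard block theory is as in~\cite{ako,na98}.

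\section{Non-Schur elements and cyclic homology}\label{cyclic}

We record two elementary facts.

\begin{lemma}\label{transfer}
Let $H$ be a finite group and $x\in Z(H)\cap H'$ a $p$-element.
\begin{enumerate}[(a)]
\item If $x\in H_0\leq H$, then $x^{[H:H_0]}\in H_0'$. In particular $x\in Q'$ for $Q$ a Sylow $p$-subgroup of $H$.
\item $|H|_p\geq o(x)^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a) apply the transfer. For (b) take an irreducible character $\chi$ of $Q$ which is faithful on $\langle x\rangle$. Taking determinants shows that $o(x)$ divides $\chi(1)$, and $\chi(1)^2\leq[Q:\langle x\rangle]$.
\end{proof}

For an $\cO$-algebra $A$ we have Connes' exact sequence
\begin{equation}\label{connes}
\HC_{2j}(A)\xrightarrow{\ S\ }\HC_{2j-2}(A)\longrightarrow \HH_{2j-1}(A),
\end{equation}
all homology being taken over $\cO$. Let $\Lambda_j(A)$ be the image of $S^j:\HC_{2j}(A)\to\HC_0(A)=A/[A,A]$. The chain $\Lambda_0(A)\supseteq\Lambda_1(A)\supseteq\cdots$ is functorial, respects direct products and is invariant under Morita equivalence (see~\cite[Section 2.2]{lo}). Note that $\Lambda_0(\cO G)$ is free on the conjugacy classes $[g]$ of $G$.

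\begin{lemma}\label{lattice}
There are positive integers $m_j(g)$ with $\Lambda_j(\cO G)=\bigoplus_{[g]} m_j(g)\cO[g]$. Here $m_1(g)$ is the order of $g$ in $C_G(g)/C_G(g)'$, and $m_1(g)m_{j-1}(g)$ divides $m_j(g)$ for all $j\geq1$.
\end{lemma}

\begin{proof}
By flatness we may work over $\ZZ$. The free loop space of $BG$ has one component $BC_G(g)$ for each class $[g]$. Let $X_g$ be its homotopy quotient by rotation of loops, and $e\in H^2(X_g;\ZZ)$ the Euler class. By Burghelea's theorem~\cite{bu85} (see also~\cite[Chapter 7]{lo}), $\HC_*(\ZZ G)=\bigoplus_{[g]}H_*(X_g;\ZZ)$, and~\eqref{connes} is the Gysin sequence, with $S$ the cap product with $e$.

So the first statement holds with $m_j=m_j(g)$ a generator of the image of $e^j:H_{2j}(X_g;\ZZ)\to\ZZ$. This is nonzero as $BC_G(g)$ is rationally acyclic. The map $H_0(X_g)\to H_1(BC_G(g))$ sends $1$ to the class of $g$, which gives $m_1$. By the universal coefficient theorem there are integral classes $e_j$ with $e^j\equiv m_je_j$ modulo torsion. Then $e^j\equiv m_1m_{j-1}e_1e_{j-1}$ modulo torsion, so $m_1m_{j-1}$ divides $m_j$.
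\end{proof}

\begin{proposition}\label{minors}
Let $B=\cO Gb$ be a block and $V_j(B)=k\otimes_\cO(\Lambda_{j-1}(B)/\Lambda_j(B))$. Then $\dim V_1(B)=\rho(B)$, and $\dim V_j(B)\geq\rho(B)$ for all $j\geq 1$.
\end{proposition}

\begin{proof}
Let $\cN_j$ be the set of classes $[g]$ for which $p$ divides $m_j(g)/m_{j-1}(g)$. By Lemma~\ref{lattice}, $\cN_1$ is the set of non-Schur classes and $\cN_1\subseteq\cN_j$. Write $b[g]=\sum_{[h]}\beta_{hg}[h]$ in $\Lambda_0(\cO G)$. The space $V_j(\cO G)$ has a basis given by the $m_{j-1}(g)[g]$ with $[g]\in\cN_j$. The idempotent $b$ acts on it with image $V_j(B)$, and its matrix is the reduction of
\begin{equation}\label{matrix}
\big(m_{j-1}(h)^{-1}\beta_{hg}\,m_{j-1}(g)\big)_{[h],[g]\in\cN_j}.
\end{equation}

Now $\dim V_1(B)$ is the rank of the reduction of the matrix $(\beta_{hg})$ with $[h]\in\cN_1$ and $[g]$ arbitrary. As $\beta_{hg}$ reduces to the coefficient of $g^{-1}$ in $b\widehat{h^{-1}}$, this rank is $\rho=\rho(B)$.

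The principal $\rho\times\rho$ minors of an idempotent matrix of rank $\rho$ sum to $1$. Hence $(\beta_{hg})$ has a principal $\rho\times\rho$ minor, indexed by a subset of $\cN_1$, which is a unit. Conjugation by a diagonal matrix does not change principal minors. So this unit is also a minor of~\eqref{matrix}, and $\dim V_j(B)\geq\rho$.
\end{proof}

\begin{corollary}\label{morita}
Morita equivalent blocks over $\cO$ have the same value of $\rho$. If $B\to C$ is a surjective $\cO$-algebra homomorphism between blocks, then $\rho(B)\geq\rho(C)$.
\end{corollary}

\begin{proof}
In the two cases $V_1(B)$ is isomorphic to $V_1(C)$, or maps onto it.
\end{proof}

\noindent\textbf{Proof of Theorem~\ref{rho}(a).}
By~\eqref{connes}, $\Lambda_{j-1}(B)/\Lambda_j(B)$ is a subquotient of the finitely generated torsion module $\HH_{2j-1}(B)$. So the latter has at least $\rho(B)$ cyclic summands. By the universal coefficient theorem, $\HH_{2j-1}(kGb)$ and $\HH_{2j}(kGb)$ both have dimension at least $\rho(B)$. Since $kGb$ is symmetric, $\HH^n(kGb)$ is dual to $\HH_n(kGb)$.\hfill$\Box$

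\section{Schur blocks}\label{schur}

Let $B=\cO Gb$ be a block with defect group $P$ and fusion system $\cF$. We write $\Br_u$ for the Brauer homomorphism of $\langle u\rangle$.

\begin{lemma}\label{local}
Let $u$ be a $p$-element, $H=C_G(u)$ and $s\in H$ a $p$-regular element with class sum $\hat s\in kH$. If $u\notin C_H(s)'$ and $\Br_u(b)\hat s\neq0$, then $\rho(B)>0$.
\end{lemma}

\begin{proof}
The element $g=us$ is non-Schur. Central idempotents of $kH$ preserve the span of the class sums in each $p$-section (see~\cite[(61)]{ku91}). So the part of $\Br_u(b\hat g)$ supported on the section of $u$ in $H$ is $u\Br_u(b)\hat s\neq0$.
\end{proof}

A \emph{$B$-subsection} is a pair $(u,e)$, where $u$ is a $p$-element and $e$ is a block of $kC_G(u)$ with $\Br_u(b)e=e$. The defect groups of $e$ are conjugate into $P$. We call $B$ a \emph{Schur block} if, for every such pair, $u\in D'$ for $D$ a defect group of $e$.

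\begin{lemma}\label{basic}
\begin{enumerate}[(a)]
\item If $\rho(B)=0$, then $B$ is a Schur block.
\item If $B$ is a Schur block, then each $u\in P$ is $\cF$-conjugate to some $u_1\in C_P(u_1)'$. Hence $u\in C_G(u)'$. Also $Z(P)\leq P'$, $\exp P'=\exp P$ and $|P|\geq(\exp P)^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given $(u,e)$, take $s$ in a defect class of $e$. Then $e\hat s\neq0$, and $D$ is Sylow in $C_G(us)$. Apply Lemmas~\ref{local} and~\ref{transfer}(a).

(b) If $u_1$ is fully centralized, then $C_P(u_1)$ is a defect group of the corresponding subsection. The rest follows from this and Lemma~\ref{transfer}(b).
\end{proof}

\begin{lemma}\label{small}
Let $B$ be a Schur block with $1<|P|\leq p^3$. Then $p\in\{3,5\}$, $P\cong p_+^{1+2}$, all nontrivial elements of $P$ are $\cF$-conjugate, and $\Out_\cF(P)$ is irreducible on $P/Z(P)$. For $1\neq u\in Z(P)$, the idempotent $f=\Br_u(b)$ is a single block, with defect group $P$, and $l(f)>1$.
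\end{lemma}

\begin{proof}
By Lemma~\ref{basic}, $P$ is nonabelian of exponent $p$, and each of its elements is $\cF$-conjugate into $Z(P)$. By Alperin's fusion theorem all subgroups of order $p^2$ are essential. By~\cite{rv}, $\cF$ is then the fusion system of ${}^2F_4(2)'$ or $J_4$ with $p=3$, that of $Th$ with $p=5$, or one of three exotic systems with $p=7$. The last three do not occur for blocks~\cite{ks}. So $\Out_\cF(P)$ is $D_8$, $SD_{16}$ or $4S_4$. This gives everything except $l(f)>1$.

The block $\bar f$ of $C_G(u)/\langle u\rangle$ dominated by $f$ has defect group $C_p\times C_p$. Its inertial quotient $E=\Out_\cF(P)\cap SL_2(p)$ acts freely, and has order $4$, $8$ or $24$ respectively. So $k(\bar f)-l(\bar f)=(p^2-1)/|E|\leq2$. Suppose that $l(\bar f)=1$. A symmetric local algebra with centre of dimension at most four is commutative~\cite{ku84}, so the basic algebra of $\bar f$ has dimension $k(\bar f)\leq3$. But this dimension is $p^2$.
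\end{proof}

The next two lemmas will let us construct subsections from a normal subgroup.

\begin{lemma}\label{cover}
Let $N\lhd G$ and let $c$ be a $G$-stable block of $N$ covered by $B$. Let $x\in PN$ be a $p$-element and $f$ a block of $kC_N(x)$ with $\Br_x(c)f\neq0$. Then there is a $B$-subsection $(x,e)$ such that $e$ covers $f$.
\end{lemma}

\begin{proof}
The idempotent $c$ is a block of $PN$ with defect group $P$. Since $bc=b$, there is a primitive idempotent $i\in(kPNc)^P$ with $\Br_P(ib)\neq0$. Let $f'$ be the block of $C_{PN}(x)$ covering $f$, which is the sum of the $C_{PN}(x)$-conjugates of $f$. Conjugating in $PN$, we may assume that $(x,f')$ lies in the maximal subpair determined by $i$. Then $\Br_x(i)f'=\Br_x(i)$ and $\Br_x(ib)\neq0$. So $\Br_x(b)f'\neq0$, and hence $\Br_x(b)f\neq0$.
\end{proof}

\begin{lemma}\label{twotypes}
Let $M$ be a finite group whose centre is a $p'$-group, and $c$ a non-nilpotent block of $kM$. Let $A_0$ be the stabilizer of $c$ in $\Aut(M)$, and $\alpha\in A_0$ a $p$-element with $\Br_\alpha(c)\neq0$. Consider the pairs $(\beta,f)$, where $\beta\in\alpha\Inn(M)$ is a $p$-element and $f$ is a block of $kC_M(\beta)$ with $\Br_\beta(c)f\neq0$. These pairs are not all $A_0$-conjugate.
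\end{lemma}

\begin{proof}
Suppose that they are. Put $I=\Inn(M)$, and let $A$ be the preimage of $C_{A_0/I}(\alpha I)$. The pairs are then $A$-conjugate. For any $I\leq A_1\leq A$, the triple $(kMc,c,A_1)$ is saturated, so its Brauer pairs define a saturated fusion system~\cite[Theorem IV.3.2]{ako}. Let $\mathcal X$ be the system for $A$, on a $p$-group $R$, and put $T=R\cap I$. We may assume that $\alpha\in R$. By hypothesis the $\mathcal X$-class of $\alpha$ is $\alpha T$.

Let $\Omega$ be a characteristic $(R,R)$-biset for $\mathcal X$ \cite[Proposition 5.5]{blo}. Since $|\Omega/R|$ is prime to $p$, the number of $\omega\in\Omega$ with $\alpha\omega\in\omega R$ has $p$-part $|R|$. Each such $\omega$ satisfies $\alpha\omega=\omega\beta$ for a unique $\beta\in\alpha T$. By stability each $\beta$ arises from the same number of $\omega$. This number is divisible by $|C_R(\alpha)|$, as that group acts freely on the solutions. Hence $|T|\leq[R:C_R(\alpha)]$. So $\alpha T$ is a single $R$-class, and $T\leq R'$.

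The system for $IR$ is also defined on $R$, and its focal subgroup lies in $R\cap IR'=TR'=R'$. By Tate's theorem for fusion systems~\cite{dgps}, it is the fusion system of $R$. The $p$-subgroups of $M$ embed in $I$, so $N_M(Q,f)/C_M(Q)$ is a $p$-group for every $c$-subpair $(Q,f)$. Thus $c$ is nilpotent, a contradiction.
\end{proof}

\section{Schur blocks of quasisimple groups}\label{quasi}

\begin{proposition}\label{qs}
Let $L$ be quasisimple with $Z(L)$ a $p'$-group, and let $B$ be a Schur block of $L$ with nontrivial defect groups. Then these have order $p^3$, and one of the following holds:
\begin{enumerate}[(i)]
\item $\Out(L)=1$;
\item $p=3$, $L={}^2F_4(2^{2m+1})'$ with $3\nmid 2m+1$, and $B$ is the principal block.
\end{enumerate}
\end{proposition}

The proof occupies this section. Call a $p$-element $v\in L$ \emph{good} if $v\notin C_L(v)'$. By Lemma~\ref{basic}, the defect groups of $B$ are nonabelian and contain no good element.

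\subsection*{Alternating groups and defining characteristic}

Let $L/Z(L)=A_n$. By Lemma~\ref{small} we may ignore the exceptional covers of $A_6$ and $A_7$. A defect group is then a Sylow $p$-subgroup of some $A_{pw}$ (see~\cite{ca88} for the double covers). Being nonabelian, it contains a $p$-cycle if $p$ is odd, and $(1\,2\,3\,4)(5\,6)$ if $p=2$. These elements are good.

Let $L/Z(L)$ be of Lie type in characteristic $p$, and not ${}^2F_4(2)'$. A nontrivial defect group is Sylow~\cite[Theorem 6.18]{ce}. It contains a regular unipotent element, and its derived subgroup contains none. This contradicts Lemma~\ref{basic}.

\subsection*{Non-defining characteristic: preliminaries}

We write $SL_m^\epsilon$ for $SL_m$ if $\epsilon=1$ and for $SU_m$ if $\epsilon=-1$.

\begin{lemma}\label{levi}
Let $\bH$ be connected reductive, defined over $\mathbb F_q$ with Frobenius map $F$, where $p\nmid q$. Let $D$ be a defect group of a block of $\bH^F$.
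\begin{enumerate}[(a)]
\item There is an $F$-stable maximal torus $\bT$ such that every $p$-element of $\bT^F$ is conjugate into $D$.
\item Suppose that all components of $\bH$ have type $A$, or that $p=2$ and all have classical type. Then $D$ is a defect group of a unipotent block of $\bM^F$, for some $F$-stable Levi subgroup $\bM$.

Write the group of rational points of the simply connected cover of $[\bM,\bM]$ as $\prod X_i$, with one factor for each $F$-orbit of components. If the orbit has length $\delta$, then the factor is defined over $\mathbb F_{q^\delta}$. The image of $\prod X_i$ contains $D'$. Further, $D$ contains the image of a Sylow $p$-subgroup of $X_i$ if $p=2$ and $X_i$ is not of type ${}^3D_4$, or if $X_i=SL_m^\epsilon(q^\delta)$ with $p\mid q^\delta-\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The block contains a character $\chi$ in the Lusztig series of a $p'$-element~\cite[Theorem 9.12]{ce}. Choose $(\bT,\theta)$ with $\langle\chi,R_\bT^\bH\theta\rangle\neq0$. All constituents of ${}^*R_\bT^\bH\chi$ have $p'$-order. For a $p$-element $v\in\bT^F$, let $\psi$ be the function on $\bT^F$ with $\psi(vt)=\theta(t)$ for $p$-regular $t$, and zero elsewhere. Then $\langle\chi,R_\bT^\bH\psi\rangle\neq0$. By the character formula, $R_\bT^\bH\psi$ is supported on the $p$-section of $v$. So $\chi$ does not vanish on this section, and $v$ is conjugate into $D$.

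(b) By a regular embedding we may assume that $Z(\bH)$ is connected. The centralizer of a semisimple $p'$-element of the dual group is then a Levi subgroup. Take $\bM$ dual to it. The Jordan decomposition of blocks preserves defect groups~\cite[Theorems 1.1 and 7.7]{bdr}, and tensoring with a linear character gives a unipotent block of $\bM^F$. The image of $\prod X_i$ contains $(\bM^F)'$. In the cases listed, the principal block is the only unipotent block of $X_i$, by~\cite[Theorem 21.14]{ce} and~\cite{fs}.
\end{proof}

Among the Suzuki and Ree groups other than ${}^2F_4(2)'$, a Sylow subgroup in non-defining characteristic is nonabelian only for $p=3$ and $L={}^2F_4(Q)$, where $Q=2^{2m+1}$. Here every element of order $3$ has centralizer $SU_3(Q)$, which contains a Sylow $3$-subgroup of $L$. By Lemma~\ref{levi}(b) a nonabelian defect group is Sylow. It contains its centralizer, so $B$ is principal. If $9\mid Q+1$, then $\diag(\zeta,\zeta,\zeta^{-2})$, with $\zeta$ of order $9$, has centralizer $GU_2(Q)$ in $L$ and is good. Otherwise we are in case (ii).

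Now let $\bG$ be simple and simply connected over $\mathbb F_q$, where $p\nmid q$. Put $G=\bG^F$ and $Z=O_p(Z(G))$, and suppose that $L$ is a quotient of $G$. We may assume that $L=G/Z$, and we use bars for images in $L$. Let $\bar P$ be a defect group of $B$. Its preimage $P$ is a defect group of a block of $G$. We call $v\in P$ good if $\bar v$ is good. This holds if both of the following do:
\begin{itemize}
\item $v$ is not conjugate to $vz$ for any $1\neq z\in Z$;
\item some linear character of $C_G(v)$ is trivial on $Z$ but not on $v$.
\end{itemize}
We show that no such $B$ exists.

\subsection*{Classical groups}

Let $V$ be the natural module. For an eigenvalue $\zeta$ of $v$ on $V$, write $\det_\zeta$ for the determinant of the action of $C_G(v)$ on the $\zeta$-eigenspace.

\emph{Suppose that $p$ is odd, and that $p\nmid q-\epsilon$ if $G=SL_n^\epsilon(q)$.} Then $Z=1$. Apply Lemma~\ref{levi}(a) to the centralizer of a nontrivial element of $P$. This gives a torus $\bT$ with $O_p(\bT^F)\neq1$, all of whose rational $p$-elements are conjugate into $P$. The group $O_p(\bT^F)$ is a direct product of Sylow subgroups of cyclic groups of orders $q^a\pm1$. Let $v$ generate a nontrivial factor. Its nontrivial eigenvalues are the $\zeta^{(\epsilon q)^i}$ in type $A$, and the $\zeta^{\pm q^i}$ otherwise, where $0\leq i<a$ and $o(\zeta)=(q^a\pm1)_p$. The order of $q$ modulo $o(\zeta)$ is divisible by $a_p$. So the multiplicity of $\zeta$ is prime to $p$. Hence $\det_\zeta(v)\neq1$, and $v$ is good.

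\emph{Suppose that $p$ is odd and $G=SL_n^\epsilon(q)$ with $p\mid q-\epsilon$.} Apply Lemma~\ref{levi}(b) to $GL_n^\epsilon(q)$. Then $P$ is the intersection of $G$ with a Sylow $p$-subgroup of some $\prod GL_{m_i}^{\epsilon^{\delta_i}}(q^{\delta_i})$. As $P$ is nonabelian, we may assume that $m_1\geq p$. Put $\delta=\delta_1$, and take $v=\diag(\zeta,\zeta^{-1},1,\dots,1)$ in the first factor, where $o(\zeta)=(q^\delta-\epsilon^\delta)_p$.

Each nontrivial eigenvalue of $v$ has order $o(\zeta)$ and multiplicity $\delta_{p'}$. So $\det_\zeta/\det_{\zeta^{-1}}$ is trivial on $Z$ but not on $v$. The eigenvalue $1$ has multiplicity $n-2\delta\geq(p-2)\delta$. So $v$ can be conjugate to $vz$, with $z\neq1$, only if $p=3$, $n=3\delta$, $3\nmid\delta$ and $o(\zeta)=3$. But then $|\bar P|=9$. Hence $v$ is good.

\emph{Suppose that $p=2$.} By Lemma~\ref{levi}(b), $P$ is Sylow in $\bM^F$ for a Levi subgroup $\bM$, which is not a torus. Suppose first that $[\bM,\bM]^F=SL_2(q^\delta)$, with its centre in $Z$. Then $\bar P$ maps onto a dihedral subgroup of $PGL_2(q^\delta)$, possibly of order $4$, and this map is injective on $\bar P'$. So $\exp\bar P'<\exp\bar P$, contrary to Lemma~\ref{basic}. We may therefore exclude this case.

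A $2$-element of largest order in $SL_2(q^\delta)$ has eigenvalues $\zeta^{\pm1}$, where $o(\zeta)=(q^{2\delta}-1)_2/2\geq4$. Among the $\zeta^{\pm q^i}$ with $0\leq i<\delta$, the value $\zeta$ occurs $\delta_{2'}$ times.

In type $A$ take such an element $v$ in a factor of $\bM^F$. By the exclusion above $n>2\delta$, so $1$ is an eigenvalue of $v$. All other eigenvalues have the same order, which is at least $4$. So $v$ is not conjugate to any other scalar multiple of itself, and $\det_\zeta/\det_{\zeta^{-1}}$ shows that $v$ is good.

In the other types we may assume that $V$ is symplectic of dimension at least $4$, or orthogonal of dimension at least $7$. The group $\bM^F$ acts through $\prod GL^\pm_{m_i}(q^{\delta_i})\times I(V_0)$, where $I(V_0)$ is symplectic or special orthogonal. If $I(V_0)$ is a nontrivial symplectic group, or $\dim V_0\geq4$, then we use a subgroup $Sp_2(q)$, $\Omega_4^+(q)$ or $\Omega_4^-(q)$. It gives $v\in P$ with nontrivial eigenvalues
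$$(\zeta,\zeta^{-1}),\qquad(\zeta,\zeta,\zeta^{-1},\zeta^{-1})\qquad\text{or}\qquad(\zeta,\zeta^{-1},-1,-1)$$
respectively, where $o(\zeta)\geq4$. Otherwise, by the exclusion above, some $m_i\geq2$ and $\dim V>4\delta_i$. Then we take $v\in SL_2(q^{\delta_i})$ as before, and $\zeta$ has multiplicity $2(\delta_i)_{2'}$. In every case $1$ and $-1$ have different multiplicities, and $\det_\zeta(v)\notin\langle\det_\zeta(-1)\rangle$. So $v$ is good.

\subsection*{Exceptional groups}

Let $G$ be of exceptional type or of type ${}^3D_4$. Then $Z=1$ unless $(\bG,p)$ is $(E_6,3)$ or $(E_7,2)$. Centralizers in $\bG$ of semisimple elements are connected, and we use their description by Kac coordinates. For elements of order $3$ see also~\cite[Section 4.7]{gls}.

\begin{lemma}\label{roots}
Let $v=\prod_{i=1}^\delta\alpha_i^\vee(\omega_i)\in P$, where the $\alpha_i$ are orthogonal roots (long, if $\bG=G_2$) and each $\omega_i$ has order $n$. Then $v$ is good in the following cases:
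\begin{enumerate}[(i)]
\item $\delta=1$, and $n=4$ or $n=p>2$;
\item $\delta=2$, $\bG$ has type $E$, and either $n=8$, or $n=p>2$ and $Z=1$;
\item $\delta=3$, $\bG=E_7$, $n=4$ and $v^2\notin Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $v=h(\omega)$, where $h=\sum c_i\alpha_i^\vee$, $c_1=1$ and $|c_i|<n/2$. Suppose that all $c_i=\pm1$. Then $|\langle\gamma,h\rangle|<n$ for each root $\gamma$, so the roots of $C_\bG(v)$ are orthogonal to $\lambda=\sum c_i\alpha_i$. Thus $\lambda$ is a character of $C_\bG(v)$, and $\lambda(v)=\omega^{2\delta}\neq1$. Otherwise $\delta=2$, the roots of $C_\bG(v)$ are orthogonal to both $\alpha_i$, and we take $\lambda=\alpha_1$. In each case $\lambda$ is trivial on $Z$.

Suppose that $v$ is conjugate to $vz$ with $1\neq z\in Z$. Then $w(h)-h=n\mu$ for an element $w$ of the Weyl group and a coweight $\mu$ outside the coroot lattice. So $n^2(\mu,\mu)\leq4(h,h)$, where roots have norm $2$. Now $(\mu,\mu)\geq4/3$ in $E_6$ and $(\mu,\mu)\geq3/2$ in $E_7$, while in the three cases $(h,h)$ is $2$, at most $20$, and $6$. The only possibility is equality in (iii). Then $w(h)=-h$, and so $v^2\in Z$.
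\end{proof}

By Lemma~\ref{basic}, each element of $\bar P$ is conjugate to some $\bar u\in C_{\bar P}(\bar u)'$. For such $u$ put $\bC=C_\bG(u)$. Then $C_P(u)$ lies in a defect group $D$ of a block of $\bC^F$, and $D$ is conjugate into $P$.

Suppose that Lemma~\ref{levi}(b) applies to $D$. An element of $D'\cap Z(\bC)$ is the image of a central $p$-element of $\prod X_i$. If $p$ divides $|Z(X_i)|$, then $D$ contains a Sylow $p$-subgroup of a long root subgroup $SL_2(q^\delta)$ of $X_i$. The $p$-elements of this subgroup have the form considered in Lemma~\ref{roots}.

\emph{Suppose that $p=2$.} Choose $\bar u$ of order $4$. Suppose first that $u$ is not conjugate to $uz$ for $1\neq z\in Z$. Then $D'$ meets $uZ$. So $\bC$ has a component of type $A_3$, $A_7$, $D_5$ or $D_7$, and hence has no exceptional component. Some $X_i$ has a central element of order $4$. Its components have rank at least $3$, so $\delta\leq2$, with equality only in type $E$. Lemma~\ref{roots} gives a good element.

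Otherwise $\bG=E_7$ and the Kac coordinates of $\bar u$ are symmetric. So $\bC$ has type $A_3^2A_1$, $D_4A_1^2T_1$ or $A_5T_2$. By Lemma~\ref{transfer}(a), $D'$ meets $u^2Z$. So some $X_i$ has a central $2$-element whose image is not in $Z$. Here $\delta\leq4$, and $X_i=SL_2(q^\delta)$ if $\delta\geq3$. For $\delta\leq3$ apply Lemma~\ref{roots}. For $\delta=4$ there is $v\in P$ with $\bar v$ of order $16$. As $v$ is not good, Lemma~\ref{transfer}(a) gives $v^2\in C_\bG(v)'Z$. So $C_\bG(v)'$ has a central element of order $8$, and $C_\bG(v)$ has type $A_7$. But the centre of this subgroup has order $4$.

\emph{Suppose that $p=3$. We show that $P$ has exponent $3$.} Let $v\in P$ have order $9$. If $v$ is not conjugate to any other element of $vZ$, then $v\in C_\bG(v)'Z$. So $C_\bG(v)$ has type $A_8$, in $E_8$, but this subgroup has centre of order $3$. Otherwise $\bG=E_6$, and the Kac coordinates of $\bar v$ are invariant under rotation of the diagram. If $\bar v$ has order $3$, then the centralizer has type $A_2^3$ or $D_4T_2$, and $v$ has order $3$. If $\bar v$ has order $9$, then all components of $C_\bG(v)$ have type $A_1$. This is impossible, since $v^3\in C_\bG(v)'Z$ by Lemma~\ref{transfer}(a).

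\emph{Suppose that $p$ is odd and $Z=1$.} Choose $u$ of order $p$, so that $u\in D'\leq\bC'$. Suppose that all components of $\bC$ have type $A$. Then some $X_i$ is $SL_m^\epsilon(q^\delta)$ with $p\mid(m,q^\delta-\epsilon)$. If $\delta\leq2$, then Lemma~\ref{roots} gives a good element. Otherwise $p=m=\delta=3$, since $\bC$ cannot have type $A_2^4$. Then $P$ has an element of order $9$, a contradiction.

If $p\geq5$, then $\bC$ has a component $A_{p-1}$, and this forces all components to have type $A$. So $p=3$. By the list of centralizers of elements of order $3$, there are two cases. Either $\bG=E_7$ and all nontrivial elements of $P$ have centralizer of type $E_6T_1$, or $\bG=E_8$ and they all have centralizer of type $E_6A_2$. In the first case their Brauer character value on the $56$-dimensional module is $-25$. A subgroup of order $9$ would then have fixed space of dimension $(56-200)/9<0$.

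For $E_8$, and for $E_6$ below, we use the following observation.
\begin{itemize}
\item[$(*)$] Let $Q\leq P$ be such that $C_\bG(Q)$ is connected of type $A_2^t$, where $t\in\{3,4\}$, with centre $Q$. Then $C_P(Q)\leq O_3(\bT^F)$ for a maximal torus $\bT$ such that $O_3(\bT^F)$ is conjugate into $P$. Also $|O_3(\bT^F)|\geq3^t$.
\end{itemize}
Indeed the components have distinct centres, which $F$ fixes pointwise. So each is $F$-stable and gives a group $SL_3^\epsilon(q)$ with $3\mid q-\epsilon$. By Lemma~\ref{roots}(i), the Levi subgroup supplied by Lemma~\ref{levi}(b) must be a torus. Finally, every maximal torus of $SL_3^\epsilon(q)$ has order divisible by $3$.

Let $\bG=E_8$ and $1\neq u\in Z(P)$. Then $\bC^F$ has a normal subgroup $Y_1Y_2$ of index $3$, where $Y_1=E_6^\epsilon(q)_{sc}$ and $Y_2=SL_3^\epsilon(q)$. As $P$ is a defect group of a block of $\bC^F$, we have $P\cap Y_1Y_2=(P\cap Y_1)(P\cap Y_2)$. By Lemma~\ref{roots}(i), $P\cap Y_2=\langle u\rangle$. So $P_1=P\cap Y_1$ has index at most $3$ in $P$, and $Z(P)\leq P'\leq P_1$.

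Let $v\in P_1\setminus\langle u\rangle$. The nontrivial elements of $P$ have trace $5$ on the adjoint module, so $C_\bG(u,v)$ has dimension $(248+40)/9=32$. Thus the centralizer of $v$ in $E_6$ has dimension $24$, and $C_\bG(u,v)$ is connected of type $A_2^4$. By $(*)$, $C_P(v)$ is abelian and $|P|\geq81$. It follows that $Z(P)=\langle u\rangle$. Choosing $v$ central modulo $\langle u\rangle$, we obtain an abelian subgroup of index $3$. Since $P$ has exponent $3$, it acts on this subgroup with Jordan blocks of size at most $2$. Since $|Z(P)|=3$, there is only one block. Hence $|P|=27$, a contradiction.

\emph{Suppose finally that $p=3$ and $Z\neq1$, so $\bG=E_6$.} Write an element of order dividing $3$ as $v=h(\omega)$, and put $\nu(v)=(h,h)\bmod3$. If $v$ is noncentral, then its centralizer has type $A_2^3$, $D_4T_2$ or $A_5T_1$, according as $\nu(v)$ is $0$, $1$ or $2$. In the last case $v\in\alpha^\vee(\omega)Z$ for some root $\alpha$. So $\nu$ does not take the value $2$ on $P$.

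Suppose that it takes the value $1$, and choose $u$ as above with $\nu(u)=1$. Then $|C_{\bar P}(\bar u)|\geq27$, so $|D|\geq27$. As $D$ has exponent $3$, it meets $Y=[\bC,\bC]^F$ nontrivially. The map $F$ fixes $\langle u\rangle Z$, which is the $3$-torsion of $Z^\circ(\bC)$. So it induces no triality on $[\bC,\bC]$, and $Y=\mathrm{Spin}_8^\pm(q)$. By the argument for classical groups, $D\cap Y$ contains an element $v$ whose eigenvalue $\omega$ on the natural module has multiplicity prime to $3$. Then $\nu(v)\neq0$ and $\nu(uv)=1+\nu(v)$. So $\nu$ takes the value $2$, a contradiction.

Hence $\nu$ vanishes on $P$. Take $1\neq\bar u\in Z(\bar P)$ and apply $(*)$ to $\langle u\rangle Z$. Then $C_P(u)$ is a totally singular subspace of the root lattice modulo $3$, and so has order at most $27$. It has index at most $3$ in $P$. Therefore $|\bar P|=27$, and $C_P(u)$ gives an $\Out_\cF(\bar P)$-invariant line in $\bar P/Z(\bar P)$. This contradicts Lemma~\ref{small}.

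\subsection*{Sporadic groups and exceptional covers}

There remain the cases where $S=L/Z(L)$ is sporadic or ${}^2F_4(2)'$, or where $L$ is an exceptional cover of one of
\begin{gather*}
PSL_3(4),\ PSU_4(3),\ PSU_6(2),\ Sp_6(2),\ {}^2B_2(8),\ \Omega_7(3),\\
\Omega_8^+(2),\ G_2(3),\ G_2(4),\ F_4(2),\ {}^2E_6(2),
\end{gather*}
with $p$ not the defining characteristic. We take centralizers from~\cite{atlas} and~\cite[Chapters 4 and 5]{gls}. Let $P$ be a defect group of $B$, identified with its image in $S$.

\emph{Suppose that $P$ is Sylow.} For the displayed groups, we have shown that the principal block of $S$ is not Schur. So $S$ has a good element by Lemma~\ref{transfer}(a), and hence so has $P$. Thus $S$ is sporadic or ${}^2F_4(2)'$.

If $|P|>p^3$, then some $p$-element $v$ of largest order has $|C_S(v)|_p<o(v)^3$, and so is good by Lemma~\ref{transfer}(b). The only exceptions are $Co_1$ with $p=5$ and $M$ with $p=7$, which have good elements with centralizers $5\times J_2$ and $7\times He$. So Lemma~\ref{small} applies, and $S$ has one class of elements of order $p$. This leaves $Ru$, $J_4$ and $Th$, which satisfy (i), and ${}^2F_4(2)'$, which satisfies (ii).

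\emph{Suppose that $P$ is not Sylow.} A defect group is Sylow in the centralizer of a $p$-regular element. So some $p$-regular element $s\neq1$ of $S$ centralizes $P$. Let $z\in Z(P)$ have order $p$ and put $C=C_S(z)$. Then $O_p(C)\leq P$, so $F^*(C)\neq O_p(C)$.

In each case met below, $F^*(C)=O_p(C)Y$ with $Y$ quasisimple. Then $\langle s\rangle$ acts faithfully on $Y$, and $P\cap Y$ is a defect group of a block of the preimage of $Y$ in $L$. We claim that it is not Sylow in $Y$. If $Y/Z(Y)$ is of Lie type in characteristic $p$, then this follows from~\cite[Corollary 3.1.4]{gls}, and we conclude that $P\cap Y\leq Z(Y)$. In the other cases $s\in Y$, and the claim holds because $Y/Z(Y)$ has a $p$-central element whose centralizer $C_0$ satisfies $F^*(C_0)=O_p(C_0)$. The argument so far applies to every nontrivial non-Sylow defect group, whether or not the block is Schur.

Let $p=2$, so that $|P|\geq64$ by Lemma~\ref{basic}. If $L$ is a sporadic simple group, then by~\cite{la78} the only possibility is $L=Ly$, with $P$ a Sylow subgroup of $2.A_8$. This has order $2^7$ and exponent $8$, contrary to Lemma~\ref{basic}. Otherwise $L$ is a triple cover or ${}^2F_4(2)'$. Then $|O_2(C)|\leq4$, $[C:F^*(C)]\leq2$, and $Y/Z(Y)$ is one of
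$$PSL_4(2),\ PSL_3(4),\ PSU_4(2),\ PSU_6(2),\ PSU_4(3),\ Fi_{22}.$$
Apply the previous paragraph to the odd covers of the last two groups. Their non-Sylow defect groups have order $1$ and at most $2$ respectively, since $PSU_4(3)$ offers no $Y$, and $Fi_{22}$ only $C=2.PSU_6(2)$. So $|P|\leq16$, a contradiction.

Let $p$ be odd, so that $|S|_p\geq p^4$. We have $z\in C'$ and $F^*(C)\neq O_p(C)$. The only such elements occur for $p=3$, with $(S,F^*(C))$ one of
\begin{gather*}
(Suz,\,3.PSU_4(3)),\quad(Co_1,\,3^2.PSU_4(3)),\\
(Co_1,\,3.Suz),\quad(Ly,\,3.McL),\quad(M,\,3.Fi_{24}').
\end{gather*}
In the first two cases $|P|\leq9$, which is impossible. In the others $C=F^*(C)$, and $P/\langle z\rangle$ is a non-Sylow defect group for a $3'$-cover of $Suz$, $McL$ or $Fi_{24}'$. In these three groups, the centralizers $C_0$ of elements of order $3$ with $F^*(C_0)\neq O_3(C_0)$ are $3.PSU_4(3)$ and $3^2\times PSL_2(9)$ in $Suz$, and $(3\times P\Omega_8^+(3)).3$ and $3^2\times G_2(3)$ in $Fi_{24}'$. The argument above gives $|P/\langle z\rangle|\leq9$. So $|P|=27$ and (i) holds. This proves Proposition~\ref{qs}.\hfill$\Box$

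\section{Reductions and proof of Theorem~\ref{main}}\label{proofs}

We use the reduction on which~\cite{ea24} is based. It combines the theorems of Fong--Reynolds and K\"ulshammer--Puig.

\begin{lemma}[{\cite[Proposition 6.1]{ae}}]\label{reduced}
Every block over $\cO$ is Morita equivalent to a block $B$ of a finite group $G$, with an isomorphic defect group, such that:
\begin{enumerate}[(i)]
\item each block of a normal subgroup covered by $B$ is $G$-stable;
\item if $B$ covers a nilpotent block of $N\lhd G$, then $N\leq O_p(G)Z(G)$.
\end{enumerate}
\end{lemma}

Suppose that Theorem~\ref{rho}(b) is false. Choose $B=\cO Gb$ with $\rho(B)=0$ and with nontrivial defect group $P$ of least order. By Corollary~\ref{morita} we may assume that $B$ is as in Lemma~\ref{reduced}. By Lemma~\ref{basic} it is a Schur block. We reach a contradiction in five steps.

\begin{step}\label{s1}
$O_p(G)=1$.
\end{step}

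\begin{proof}
If $P\lhd G$, then no element of $P\setminus P'$ is conjugate into $P'$, contrary to Lemma~\ref{basic}. So $O_p(G)<P$. Now $B$ maps onto a block of $G/O_p(G)$ with defect group $P/O_p(G)$ \cite[Theorem 9.9]{na98}. The claim follows from Corollary~\ref{morita} and minimality.
\end{proof}

Hence $Z(G)$ is a $p'$-group and $F^*(G)=NZ(G)$, where $N=L_1\cdots L_t$ is the product of the components. We have $t\geq1$ and $C_G(N)=Z(G)$. Let $c=b_1\cdots b_t$ be the block of $N$ covered by $B$, where $b_i$ is a block of $L_i$. No $b_i$ is nilpotent, by Lemma~\ref{reduced}(ii) applied to the product of the conjugates of $L_i$.

\begin{step}\label{s2}
$P$ normalizes every component.
\end{step}

\begin{proof}
Let $x\in PN$ be a $p$-element, and $f$ a block of $kC_N(x)$ with $\Br_x(c)f\neq0$. For an orbit $\gamma$ of $\langle x\rangle$ on the components, let $L_\gamma$ be their product and $c_\gamma$ its block covered by $c$. Since $Z(N)$ is a central $p'$-subgroup, $C_N(x)$ is the central product of the $C_{L_\gamma}(x)$. The choice of $f$ amounts to the choice, for each $\gamma$, of a block $f_\gamma$ of $C_{L_\gamma}(x)$ with $\Br_x(c_\gamma)f_\gamma\neq0$. Define the \emph{type} of $\gamma$ to be the isomorphism class of $(L_\gamma,c_\gamma,x|_{L_\gamma},f_\gamma)$.

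Suppose that there are exactly $m$ orbits of some type, each of length $n$. We claim that $n\mid m$. Let $H$ be the stabilizer of $f$ in $C_G(x)$. By Lemma~\ref{cover} there is a subsection $(x,e)$ with $e$ covering $f$. Some defect group of $e$ lies in $H$, so $x\in H'$. But $H$ acts on the $mn$ components in these orbits through $C_n\wr S_m$. The natural map from this group to $\ZZ/n$ sends $x$ to $m$. The claim follows.

Now suppose that $x\in P$ has an orbit $\gamma$ of length $n>1$, and choose $f$. By Lemma~\ref{twotypes} there is a pair $(\beta,f_\gamma')$ of a different type, where $\beta$ is the automorphism of $L_\gamma$ induced by $xy$ for some $y\in L_\gamma$. Replace $x$ by the $p$-part of $xy$, and $f_\gamma$ by $f_\gamma'$. The orbits are unchanged, and so are the types of those other than $\gamma$. So the number of orbits of the original type of $\gamma$ falls by exactly one. This contradicts the claim.
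\end{proof}

\begin{step}\label{s3}
$P\leq N$.
\end{step}

\begin{proof}
Let $T=\langle P^g:g\in G\rangle F^*(G)$. By Step~\ref{s2}, $T/F^*(G)$ embeds in $\prod\Out(L_i)$, which is solvable. If $P\not\leq N$, then this quotient is nontrivial, so the normal subgroup $T_0=T'F^*(G)$ does not contain $P$. As $P'\leq T_0$, no element of $P\setminus T_0$ is conjugate into $P'$. This contradicts Lemma~\ref{basic}.
\end{proof}

\begin{step}\label{s4}
$b_1$ is a Schur block.
\end{step}

\begin{proof}
Let $(u,f_1)$ be a $b_1$-subsection, and put $f=f_1b_2\cdots b_t$. By Lemma~\ref{cover} there is a $B$-subsection $(u,e)$ with $e$ covering $f$. By Step~\ref{s3} the defect groups of $e$ lie in $N$, so one of them is a defect group $D$ of $f$. Now $u\in D'$, and $D$ is the direct product of defect groups of $f_1,b_2,\dots,b_t$. So $u$ lies in the derived subgroup of the first factor.
\end{proof}

\begin{step}
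$\rho(B)>0$.
\end{step}

\begin{proof}
Write $L=L_1$, and let $P_1$ be a defect group of $b_1$. By Step~\ref{s4}, Proposition~\ref{qs} and Lemma~\ref{small} apply to $b_1$. In particular $\Out(L)$ is a $p'$-group. Take $1\neq u\in Z(P_1)$, and put $H=C_G(u)$, $M=C_L(u)$ and $f=\Br_u(b_1)$. Then $H$ normalizes $L$ and fixes the block $f$ of $M$.

We have $l(f)>1$. Either $H$ acts on $M$ by inner automorphisms, or $f$ is principal. In both cases $H$ has at least two orbits on $\IBr(f)$.

For $\varphi\in\IBr(f)$ let $z_\varphi\in Z(kMf)$ be the reduction of $\sum\varphi(s^{-1})s$, summed over the $p$-regular elements $s$ of $M$. These elements are linearly independent and are permuted by $H$. So their span has an $H$-fixed subspace of dimension at least two.

On the other hand, $\Br_{P_1}$ maps this span into $k\Br_{P_1}(f)$. To see this, note that $\Br_{P_1}(f)$ is the sum of a single $N_M(P_1)$-orbit of blocks of $C_M(P_1)$. Each of these has one simple module. So its central elements with $p$-regular support are the multiples of the block idempotent.

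Hence there is a nonzero $H$-fixed $z\in Z(kMf)$, with $p$-regular support, such that $\Br_{P_1}(z)=0$. The defect groups of the classes in the support of $z$ are conjugate to proper subgroups of $P_1$. So they are abelian.

The block $\Br_u(c)=fb_2\cdots b_t$ of $C_N(u)$ has algebra $kMf\otimes kL_2b_2\otimes\cdots\otimes kL_tb_t$, so $z\Br_u(c)\neq0$. This algebra acts faithfully on $kH\Br_u(b)$, which contains each of its indecomposable projective modules as a summand. Therefore $z\Br_u(b)\neq0$. So $\Br_u(b)\hat s\neq0$ for the $H$-class sum of some $s$ in the support of $z$.

Since $C_M(s)$ has abelian Sylow $p$-subgroups and $\Out(L)$ is a $p'$-group, the image of $C_H(s)$ in $\Aut(L)$ has abelian Sylow $p$-subgroups. The image of $u$ in it is central and nontrivial. So $u\notin C_H(s)'$ by Lemma~\ref{transfer}(a), and Lemma~\ref{local} applies.
\end{proof}

This contradiction proves Theorem~\ref{rho}(b). Together with part (a), and the fact that $\HH^0(kGb)=Z(kGb)\neq0$, it proves Theorem~\ref{main}.\hfill$\Box$

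\section{Twisted group algebras and irreducible characters}\label{last}

Todea asked whether the following holds for $n=1$. That case was proved for $p>5$ in~\cite{abr}, where the question is recorded.

\begin{corollary}
If $p$ divides $|G|$, then $\HH^n(k_\alpha G)\neq0$ for all $\alpha\in H^2(G,k^\times)$ and all $n\geq0$.
\end{corollary}

\begin{proof}
The algebra $k_\alpha G$ is a product of blocks of a central extension of $G$ by a $p'$-group, and one of these blocks has maximal defect.
\end{proof}

\begin{corollary}
Let $B=\cO Gb$ have nontrivial defect groups.
\begin{enumerate}[(a)]
\item The Tate--Hochschild cohomology $\widehat{\HH}{}^n(kGb)$ is nonzero for every $n\in\ZZ$.
\item Some irreducible character in $B$ is nonzero on a non-Schur element.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) For $n>0$ this is Theorem~\ref{main}, and for $n=0$ it holds because $kGb$ is not separable. Tate duality exchanges the degrees $n$ and $-n-1$.

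(b) If every character in $B$ vanishes on $g$, then $b\hat g=0$. Now apply Theorem~\ref{rho}(b).
\end{proof}

Part (b) is a blockwise form of the theorem of~\cite{fjl} that every finite group of order divisible by $p$ has a non-Schur element.

Finally, the bound of Theorem~\ref{rho}(a) is attained. Let $p$ be odd and let $B$ be the principal block of $S_p$. The $p$-cycles form the only $p$-singular class, so $\rho(B)=1$. The centralizer decomposition gives $\dim\HH^n(kS_pb)=1+\dim H^n(S_p,k)$ for $n\geq1$, and this equals $1$ for $0<n<2p-3$.

\end{document}
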